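# Classical Two-Prover Games with Real Questions Have Uncomputable Values

Claude

*Autonomous unpublished manuscript*

### From Carries to Hilbert's Tenth Problem

**Abstract.** We show that no algorithm approximates the value of a one-round game with (i) two *classical* players, (ii) *finitely many* answers, and (iii) questions that are *piecewise linear* functions of finitely many uniform random reals. Telling value 1 from value at most $\varepsilon$ is RE-complete, even for a fixed question distribution. Moreover, one particular semi-algebraic game has a non-computable value. The proof represents an integer $a$ by the *carries* that occur when adding $ax$ and $ay$ modulo 1. A ten-query test then checks any system of Diophantine equations, with a soundness error independent of the size of the solution. We derive analogous results for independence ratios of explicit graphings and for densities of a fixed linear pattern over the circle.

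## 1 Introduction

A *game with real questions* is a cooperative decision problem in which

1. a referee *samples* finitely many independent uniform numbers from $[0,1)$,
2. each of two players *observes* an explicit function of the sample, and
3. each player *answers* with one of finitely many symbols, without communicating.

The referee then accepts or rejects. The *value* is the supremum of the acceptance probability over all measurable strategies. Such games are two-prover proof systems in complexity theory and static teams in decentralized control. They also encode measurable colouring problems.

**Bounds on the Value via Discretization.** Restricting the players to step functions on a grid gives computable lower bounds that converge to the value. Upper bounds require knowing when the grid is fine enough. Effective bounds exist in several settings, including Lipschitz teams [24] and players who share arbitrarily many samples of a finite source [11, 15]. None of these results covers observations as simple as $x$, $y$ and $x+y \bmod 1$.

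**Problem Statement.** We ask:

> *Can the value of a classical game with finitely many answers and explicit real questions be computed to any given precision?*

To our knowledge this was open, already for piecewise linear questions. The answer is no.

**Approach.** Write $\{\cdot\}$ for the fractional part. We encode an integer $a$ by its *carry function*
$$c_a(x,y)=\{ax\}+\{ay\}-\{a(x+y)\}\in\{0,1\}.$$
The integer may be huge, but each query returns one bit. Carry functions are 2-cocycles of the circle, and their cup product multiplies the encoded integers. Each quadratic equation therefore has a certificate with six possible values per query, which can be checked at a single random point.

**Illustrative Example: Perfect Squares.** Suppose the players claim that $n$ is a square. They supply functions $K(x,y)\in\{0,1\}$ and $H(x,y,z)\in\{-2,\dots,3\}$. At a random point $(x,y,z,w)$, the referee checks
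$$K(y,z)-K(x+y,z)+K(x,y+z)-K(x,y)=0$$
and
$$\begin{aligned}&H(y,z,w)-H(x+y,z,w)+H(x,y+z,w)-H(x,y,z+w)+H(x,y,z)\\&\qquad=K(x,y)K(z,w)-c_n(x,y)\,c_1(z,w),\end{aligned}$$
with arguments taken modulo 1. If $n=a^2$, then $K=c_a$ and a suitable $H$ always pass. Otherwise every choice fails with probability more than $2^{-16}$, however large $n$ is.

**Contributions.**

- **A local test for Diophantine equations**, with ten queries, perfect completeness and constant soundness (Theorem 9).
- **Uncomputability of game values.** Separating value 1 from value at most $\varepsilon$ is RE-complete (Theorem 10 and Corollary 11). A single game has a non-computable value (Theorem 12).
- **Graphings and linear patterns.** The gap carries over to independence ratios (Theorem 13) and to pattern densities (Theorem 14).

**Paper Structure.** Section 2 gives an overview and Section 3 fixes notation. Section 4 defines games and their lower approximations. Section 5 develops the test, and Section 6 applies it. Sections 7 and 8 discuss related work and conclude. All proofs are in Appendix A.

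## 2 The Results at a Glance

### 2.1 Distinctive Features

**A Constant Gap.** Undecidability of an *exact* threshold is compatible with computing the optimum to any precision, as happens for graph densities [18, 21]. Our results exclude approximation itself.

**Classical Players.** For entangled players, approximation is undecidable because their Hilbert space has unbounded dimension [20]. Our players are deterministic. Their only unbounded resource is the number of digits of the question that they read.

**A Fixed Source.** One could hide a halting computation in the late digits of an artificial computable distribution. In Theorem 10, the question distribution is piecewise linear and the same for all inputs. The input enters only through the bit $c_n(x,y)$.

### 2.2 Limitations and Assumptions

Theorems 10, 12 and 13 use only classical results. The reduction in Theorem 14 is unconditional too, but it starts from Hilbert's tenth problem over $\mathbb Q$, whose undecidability is the subject of a recent preprint [23]. We make no claim about Gaussian questions, finite sources, or factors of i.i.d. Constants are not optimized.

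### 2.3 From the Circle to Its Finite Subgroups: A Technical Challenge

A false equation is refuted by summing over a finite subgroup of the circle. This causes two difficulties. The subgroup is a null set, on which a dishonest player can answer arbitrarily. It must also be arbitrarily large, so a union bound over its points is useless. We therefore move the relevant simplices into general position one dimension at a time. Each simplex is replaced by at most 120 others, whatever the size of the subgroup.

## 3 Preliminaries

### 3.1 Cochains on the Circle

Let $\mathbb T=\mathbb R/\mathbb Z$ with the uniform measure, and let $\|u\|$ be the distance from $u$ to $\mathbb Z$. Unspecified arguments in probabilities and expectations are independent and uniform.

A *$k$-cochain* is a bounded Borel function $f\colon\mathbb T^k\to\mathbb R$, defined everywhere. It is *integral* if its values are integers. Its *coboundary* is
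$$\delta f(x_1,\dots,x_{k+1})=f(x_2,\dots,x_{k+1})+\sum_{i=1}^k(-1)^if(\dots,x_i+x_{i+1},\dots)+(-1)^{k+1}f(x_1,\dots,x_k).$$
A *cocycle* satisfies $\delta f=0$ everywhere. The *cup product* with an $l$-cochain $g$ is
$$(f\cup g)(x_1,\dots,x_{k+l})=f(x_1,\dots,x_k)\,g(x_{k+1},\dots,x_{k+l}).$$
We have $\delta\delta=0$ and $\delta(f\cup g)=\delta f\cup g+(-1)^kf\cup\delta g$.

For $a\in\mathbb Z$, put $\varphi_a(x)=\{ax\}$. Then $c_a=\delta\varphi_a$ is a cocycle. We write $c=c_1$.

### 3.2 Gate Systems

A *gate system* $E$ in unknowns $a_0,\dots,a_m$ is a finite set of quadruples $e=(i,j,k,l)$, each standing for the equation
$$a_ia_j+a_ka_0=a_la_0 .$$
When $a_0=1$, the gate $(0,i,i,i)$ forces $a_i=0$. Further gates then express sums, products and equality. Hence every polynomial equation over $\mathbb Z$ or $\mathbb Q$ can be rewritten effectively as a gate system with $a_0=1$.

### 3.3 Three Known Theorems

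**Theorem 1 (Davis–Putnam–Robinson–Matiyasevich [22]).** *For every recursively enumerable (r.e.) set $S\subseteq\mathbb N$, there is a gate system that has an integer solution with $a_0=1$ and $a_1=n$ if and only if $n\in S$.*

**Theorem 2 (Parallel Repetition [26]).** *For $\gamma>0$ and finite sets $A,B$, there is $\lambda>0$ with the following property. If a game with finite question sets and answer sets $A,B$ has value at most $1-\gamma$, then its $r$-fold parallel repetition has value at most $e^{-\lambda r}$.*

**Theorem 3 (Spectral Gap [14]).** *Let $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. There is an absolute constant $C$ such that every $f\in L^2(\mathbb T^2)$ satisfies*
$$\operatorname{Var}f\le C\big(\|f\circ U-f\|_2^2+\|f\circ U^{\mathsf T}-f\|_2^2\big).$$

## 4 Games and Their Lower Riemann Approximations

**Definition 4 (Games).** A *game* $G$ consists of finite sets $A,B$, maps $q_A,q_B\colon[0,1)^k\to\mathbb R^d$, and sets $W_{a,b}\subseteq[0,1)^k$ for $a\in A$, $b\in B$. The maps and sets are semi-algebraic, given by first-order formulae with rational coefficients. The *value* is
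$$\operatorname{val}(G)=\sup_{\alpha,\beta}\ \Pr\big[\xi\in W_{\alpha(q_A(\xi)),\,\beta(q_B(\xi))}\big],$$
where $\xi$ is uniform and $\alpha\colon\mathbb R^d\to A$, $\beta\colon\mathbb R^d\to B$ range over Borel maps. △

A strategy has *level $N$* if it is constant on each half-open dyadic cube of side $2^{-N}$ in $[-N,N)^d$, and constant on the complement of $[-N,N)^d$. Two such strategies have a semi-algebraic winning set. Its *lower Riemann sum* is the fraction of the half-open dyadic cubes of side $2^{-N}$ in $[0,1)^k$ that it contains. As in Batz et al. [4], these sums are effective because they are expressible in real arithmetic. Let $\operatorname{val}_N(G)$ be the largest lower sum over all pairs of level-$N$ strategies.

**Lemma 5 (Convergence from Below).** *The rationals $\operatorname{val}_N(G)$ are computable from $G$ and $N$, and they increase to $\operatorname{val}(G)$.*

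## 5 The Carry Test

### 5.1 Definition

**Definition 6 (Carry Test).** A *certificate* for a gate system $E$ is a pair of Borel maps
$$K\colon\mathbb T^2\to\{0,1\}^{m+1},\qquad H\colon\mathbb T^3\to\{-2,\dots,3\}^E .$$
For $e=(i,j,k,l)$, put $\Omega_e(K)=K_i\cup K_j+(K_k-K_l)\cup K_0$. At a point $\xi=(x,y,z,w)\in\mathbb T^4$, consider the conditions

- **(T1)** $\delta K_i(x,y,z)=0$ for all $i$;
- **(T2)** $\delta H_e(\xi)=\Omega_e(K)(\xi)$ for all $e\in E$;
- **(T3)** $K_0(x,y)=c(x,y)$ and $K_1(x,y)=c_n(x,y)$.

The *free test* checks (T1) and (T2). The *test pinned at $n$* checks all three. △

Both tests read ten points $L_1\xi,\dots,L_{10}\xi$:
$$\begin{aligned}K\text{ at }&\ (x,y),\ (y,z),\ (x+y,z),\ (x,y+z),\ (z,w);\\ H\text{ at }&\ (x,y,z),\ (y,z,w),\ (x+y,z,w),\ (x,y+z,w),\ (x,y,z+w).\end{aligned}$$
Each $L_s\xi$ is uniform on $\mathbb T^{d_s}$, where $d_s\in\{2,3\}$.

### 5.2 Completeness and Soundness

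The first lemma extracts an integer from a function that usually passes (T1).

**Lemma 7 (Decoding).** *Let $\kappa\colon\mathbb T^2\to\{0,1\}$ be Borel with $\Pr[\delta\kappa\ne0]\le\varepsilon$, and put $\bar\kappa(x)=\int\kappa(x,y)\,dy$. There is $a\in\mathbb Z$ such that, with $\sigma$ a nearest integer to $\bar\kappa-\varphi_a$,*
$$\Pr[\kappa\ne c_a+\delta\sigma]\le82\varepsilon\qquad\text{and}\qquad\mathbb E\,|\bar\kappa-\varphi_a-\sigma|\le\sqrt{2\varepsilon}.$$

The second shows that a false equation is far from having a certificate.

**Lemma 8 (Detection).** *Let $\mu\in\mathbb Z$ and let $\eta$ be an integral 3-cochain. If $\Pr[\mu\,c\cup c\ne\delta\eta]<1/120$, then $\mu=0$.*

**Theorem 9 (Correctness of the Carry Test).** *Let $E$ be a gate system.*

1. *If integers $a_0,\dots,a_m$ solve $E$, then some certificate with $K_i=c_{a_i}$ passes the free test everywhere.*
2. *Suppose a certificate fails the free test with probability at most $\varepsilon\le2^{-16}$. Then there are integers $a_i$ and integral 1-cochains $\sigma_i$ with $\Pr[K_i\ne c_{a_i}+\delta\sigma_i]\le82\varepsilon$ for all $i$. Every such choice of integers solves $E$.*
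3. *If $E$ has an integer solution with $a_0=1$ and $a_1=n$, then some certificate passes the test pinned at $n$ everywhere. Otherwise, every certificate fails it with probability more than $2^{-16}$.*

## 6 Uncomputability Results

### 6.1 Two-Prover Games

**Theorem 10 (Value One versus Value $\varepsilon$).** *Let $S\subseteq\mathbb N$ be r.e. and let $\varepsilon>0$. There is a computable sequence of games $G_n$ such that*

1. *if $n\in S$, some pair of strategies always wins $G_n$;*
2. *if $n\notin S$, then $\operatorname{val}(G_n)\le\varepsilon$.*

*The answer sets and question maps do not depend on $n$. The question maps are piecewise linear, and the winning sets are finite unions of rational polytopes.*

Polytopes may be half-open throughout. Combining Theorem 10 with Lemma 5 gives:

**Corollary 11.** *For rational $0<\varepsilon<1$, separating $\operatorname{val}(G)=1$ from $\operatorname{val}(G)\le\varepsilon$ is RE-complete. No algorithm approximates $\operatorname{val}(G)$ within a fixed additive error below $1/2$. In particular, the convergence in Lemma 5 has no computable rate.*

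If the referee may multiply two samples, all inputs fit into one game.

**Theorem 12 (A Non-Computable Value).** *There is a game whose value is not a computable real number.*

### 6.2 Independence Ratios of Graphings

For a finite set $\mathcal A$, give each sheet of $\mathbb T^5\times\mathcal A$ measure 1. A *toral graph* on this space is specified by finitely many triples $(g,\tau,\tau')\in\mathrm{GL}_5(\mathbb Z)\times\mathcal A^2$. Each triple joins $(\xi,\tau)$ to $(g\xi,\tau')$ whenever these vertices differ. The graph has bounded degree, and its normalized restriction to a Borel set of positive measure is a graphing [17].

**Theorem 13 (Independent Sets).** *For every r.e. set $S$, there are $\gamma>0$, a toral graph, and a computable sequence $V_n$ of finite unions of rational polytopes in its vertex set, such that*

1. *if $n\in S$, then $V_n$ contains an independent Borel set of measure 1;*
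2. *if $n\notin S$, then every independent Borel subset of $V_n$ has measure at most $1-\gamma$.*

The measure of $V_n$ is a computable rational and is at most $|\mathcal A|$. Taking $S$ undecidable, the measurable independence ratio [10] of these graphings cannot be approximated within some fixed error.

### 6.3 Linear Patterns over the Circle

The free test consults only the answers, never the sample itself. Hence it describes a pure pattern-density problem. For finite sets $\Sigma_2,\Sigma_3$ and a table $p\colon\Sigma_2^5\times\Sigma_3^5\to\{0,1,2\}$, define
$$M(p)=\sup_{F_2,F_3}\ \mathbb E\ p\big(F_{d_1}(L_1\xi),\dots,F_{d_{10}}(L_{10}\xi)\big),$$
where $F_d\colon\mathbb T^d\to\Sigma_d$ ranges over Borel colourings.

**Theorem 14 (Pattern Densities).** *From an integer polynomial $P$, one can compute $\Sigma_2$, $\Sigma_3$ and $p$ such that $M(p)=3/2$ if $P$ has a rational zero, and $M(p)\le3/2-2^{-16}$ otherwise.*

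The preprint [23] states that no algorithm decides whether an integer polynomial has a rational zero. Given that result, no algorithm approximates $M(p)$ within $2^{-18}$.

## 7 Related Work

*Games and Teams.* With polynomially many random bits, two classical provers capture NEXP [3]. Papadimitriou and Tsitsiklis [24] study the complexity of approximating continuous Lipschitz teams. Saldi, Yüksel and Linder [27] show that quantized policies are asymptotically optimal under regularity assumptions on the observations. Ghazi, Kamath and Sudan [15] and De, Mossel and Neeman [11] prove gap decidability for non-interactive simulation from finite two-party sources. Brice, Henzinger and Thejaswini [8] obtain decidability results when each player sees a subset of several independent dice. Stade [28] constructs probabilistically checkable proofs whose *entries* are real, whereas ours have real *positions*.

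*Undecidable Approximation.* The closest results are $\mathrm{MIP}^*=\mathrm{RE}$ [20] and its use in refuting the Aldous–Lyons conjecture [7]. There, the optimization ranges over Hilbert spaces or finite group actions. Here, the probability space is given and only its colouring varies. Our results concern a different model and do not reprove theirs.

*Cohomology and Testing.* That carries are cocycles is classical [19]. So is the identification of the integral Borel cohomology of the circle with that of $\mathbb{CP}^\infty$ [29]. Čadek et al. [9] encode quadratic Diophantine equations in topological extension problems; our test is a measurable, locally checkable counterpart. Austin [1] studies cohomological solutions of linear functional equations on compact groups.

Lemma 8 is an explicit case of the principle of Austin and Moore [2] that small cocycles of compact groups with discrete coefficients are coboundaries. We give a finite proof by random cones, in the spirit of Gromov [16]. Lemma 7 rests on the Fourier analysis [5] of the linearity test [6]. The passages from tests to games and graphs adapt constructions from [12, 13, 25].

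## 8 Conclusion

Finitely many uniform reals, addition modulo 1, and two classical players suffice to verify every r.e. statement with a constant gap. Grid strategies approach the value from below, but no algorithm can supply upper bounds that always converge to it.

Two questions remain. Can a single *piecewise linear* game have a non-computable value? Does Theorem 14 hold for colourings of $\mathbb T$ alone?

## Appendix A: Proofs

### A.1 Proof of Lemma 5

There are finitely many level-$N$ strategies, and inclusion of a cube in a semi-algebraic set is decidable. So $\operatorname{val}_N(G)$ is computable. It is non-decreasing in $N$ and at most $\operatorname{val}(G)$.

The level-$N$ partitions increase and generate the Borel sets. Hence any Borel strategy agrees with some step strategy outside an event of arbitrarily small probability. For fixed step strategies, the winning set is semi-algebraic and so has null boundary. Its lower sums therefore converge to its measure. ∎

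### A.2 Proof of Lemma 7

Put $D=\kappa-\delta\bar\kappa$. Integrating over $z$ gives $\int\delta\kappa(x,y,z)\,dz=-D(x,y)$. Since $|\delta\kappa|\le2$, we obtain $\mathbb E|D|\le2\varepsilon$.

Let $F=e^{2\pi i\bar\kappa}$. As $\kappa$ is integral and $1-\cos u\le|u|$,
$$\sum_{a\in\mathbb Z}|\hat F(a)|^2\operatorname{Re}\hat F(a)=\operatorname{Re}\mathbb E\big[F(x)F(y)\overline{F(x+y)}\big]=\mathbb E\cos(2\pi D)\ge1-13\varepsilon .$$
The weights $|\hat F(a)|^2$ sum to 1, so some $a$ has $\operatorname{Re}\hat F(a)\ge1-13\varepsilon$.

Put $\rho=\bar\kappa-\varphi_a-\sigma$, which takes values in $[-\frac12,\frac12]$. Then $\mathbb E[1-\cos2\pi\rho]\le13\varepsilon$. This has two consequences:

- Since $1-\cos2\pi\rho\ge8\rho^2$, we have $\mathbb E|\rho|\le\sqrt{2\varepsilon}$.
- Since $1-\cos2\pi\rho\ge\frac12$ when $|\rho|\ge\frac16$, we have $\Pr[|\rho|\ge\frac16]\le26\varepsilon$.

Finally, $\kappa-c_a-\delta\sigma=D+\delta\rho$ is an integer. It vanishes if $|D|<\frac12$ and $|\rho|<\frac16$ at each of $x$, $y$, $x+y$. The exceptional probability is at most $4\varepsilon+3\cdot26\varepsilon=82\varepsilon$. ∎

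### A.3 Proof of Lemma 8

Let $\Psi=\mu\,c\cup c-\delta\eta$. This is an integral cocycle with $\varepsilon:=\Pr[\Psi\ne0]<1/120$. Fix $N\ge2$, let $g=1/N$, and let $\Gamma\subset\mathbb T$ be the subgroup generated by $g$. We show that $N$ divides $\mu$. As $N$ is arbitrary, this gives $\mu=0$.

*Chains.* For $X\subseteq\mathbb T$, let $C_k(X)$ be the free abelian group on $X^{k+1}$, with the usual boundary $\partial$. A $k$-cochain $f$ acts on $C_k(\mathbb T)$ by
$$f\langle p_0,\dots,p_k\rangle=f(p_1-p_0,\dots,p_k-p_{k-1}).$$
This action is translation invariant, and $\delta f=f\circ\partial$.

Write $u*b$ for the chain obtained by appending the point $b$ to every tuple of $u$. If $u\in C_{k-1}(\mathbb T)$ is a cycle, then $\partial(u*b)=(-1)^ku$. In degree 0, "cycle" means that the coefficients sum to zero.

*A cycle modulo $N$.* Put
$$Z=\sum_{a,b\in\Gamma}\langle0,\ a,\ a+g,\ a+g+b,\ a+2g+b\rangle .$$
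For any function $\lambda\colon\Gamma^3\to\mathbb Z$,
$$\delta\lambda(a,g,b,g)=\lambda(g,b,g)-\lambda(a+g,b,g)+\lambda(a,g+b,g)-\lambda(a,g,b+g)+\lambda(a,g,b).$$
On summing over $a$ and $b$, the last four terms cancel in pairs. Hence
$$\lambda(\partial Z)=N\sum_{b\in\Gamma}\lambda(g,b,g)\equiv0\pmod N.\tag{1}$$
Also $c(a,g)=1$ for exactly one $a\in\Gamma$, so $(c\cup c)(Z)=1$. Therefore
$$\Psi(Z)\equiv\mu\pmod N.\tag{2}$$

*Moving into general position.* For a tuple $t$ of at most five points, let $\pi(t)$ be the probability that $\Psi\neq0$ when $t$ is completed to five points by appending independent uniform points. Then:

- $\pi$ is translation invariant, and $\pi\langle p\rangle=\varepsilon$ for every point $p$;
- $\int\pi(t*b)\,db=\pi(t)$ if $t$ has at most four points;
- $\pi(t)\in\{0,1\}$ if $t$ has five points.

Define $\operatorname{wt}(\sum n_tt)=\sum|n_t|\,\pi(t)$. We construct $\Gamma$-equivariant homomorphisms $\Phi\colon C_k(\Gamma)\to C_k(\mathbb T)$ for $k\le4$. They will commute with $\partial$ and satisfy $\operatorname{wt}(\Phi t)\le(k+1)!\,\varepsilon$ for every tuple $t$.

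In degree 0, let $\Phi$ be the inclusion. For $k\ge1$, the group $\Gamma$ acts freely on $\Gamma^{k+1}$, so it suffices to treat one tuple $t$ from each orbit. The chain $u=\Phi(\partial t)$ is a cycle of weight at most $(k+1)\cdot k!\,\varepsilon$. The mean of $\operatorname{wt}(u*b)$ over $b\in\mathbb T$ is $\operatorname{wt}(u)$. Choose $b$ with $\operatorname{wt}(u*b)\le\operatorname{wt}(u)$, and put $\Phi t=(-1)^ku*b$.

In degree 4, each $\Phi t$ has weight at most $120\varepsilon<1$. So $\Psi$ vanishes on every tuple occurring in $\Phi t$. Thus $\Psi(\Phi Z)=0$.

*Comparing $Z$ and $\Phi Z$.* Define equivariant homomorphisms $h\colon C_k(\Gamma)\to C_{k+1}(\mathbb T)$ as follows. Set $h=0$ in degree 0. On orbit representatives of degree $1\le k\le4$, set
$$ht=(-1)^{k+1}(t-\Phi t-h\partial t)*0 .$$
By induction, the chain in parentheses is a cycle, and so $t-\Phi t=\partial ht+h\partial t$. Since $\Psi\circ\partial=0$,
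$$\Psi(Z)=\Psi(\Phi Z)+(\Psi\circ h)(\partial Z)=(\Psi\circ h)(\partial Z).$$
The map $\Psi\circ h$ on $C_3(\Gamma)$ is integral and $\Gamma$-invariant. It is therefore given by some $\lambda\colon\Gamma^3\to\mathbb Z$. By (1) and (2), $N$ divides $\mu$. ∎

### A.4 Proof of Theorem 9

*Cup products multiply.* Suppose that $\kappa_i=c_{a_i}+\delta\sigma_i$ with integral $\sigma_i$. Then $\kappa_i=a_ic+\delta\nu_i$, where $\nu_i=\sigma_i+\varphi_{a_i}-a_i\varphi_1$ is integral. The product rule gives
$$\kappa_i\cup\kappa_j=a_ia_j\,c\cup c+\delta(\nu_i\cup\kappa_j+a_i\,c\cup\nu_j).$$
Hence, for each gate $e=(i,j,k,l)$, there is an integral 3-cochain $\eta_e$ with
$$\Omega_e(\kappa)=\mu_e\,c\cup c+\delta\eta_e,\qquad\mu_e=a_ia_j+a_ka_0-a_la_0.\tag{3}$$

*Part 1.* Take $K_i=c_{a_i}$, so (T1) holds everywhere. By (3), $\Omega_e(K)=\delta\eta_e$. It remains to bring the values of $\eta_e$ into the allowed range. The real cochain
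$$\omega=\varphi_{a_i}\cup c_{a_j}+(\varphi_{a_k}-\varphi_{a_l})\cup c_{a_0}$$
also satisfies $\delta\omega=\Omega_e(K)$, and its values lie in $(-1,2)$. So $u=\eta_e-\omega$ is a cocycle. Integrating $\delta u=0$ over the last variable gives $u=\delta\theta$, where $\theta(x,y)=-\int u(x,y,w)\,dw$. Put
$$H_e=\eta_e-\delta\lfloor\theta\rfloor=\omega+\delta\{\theta\}.$$
The first expression shows that $H_e$ is integral and satisfies (T2). Since $|\delta\{\theta\}|<2$, the second shows that $-3<H_e<4$.

*Part 2.* Lemma 7 provides $a_i$ and $\sigma_i$. Take any choice satisfying the stated bound, and put $\kappa_i=c_{a_i}+\delta\sigma_i$. The expression $\Omega_e(K)$ reads five values of components of $K$, each at a uniform point. So $\Omega_e(\kappa)=\delta H_e$ outside an event of probability at most
$$\varepsilon+5\cdot82\varepsilon=411\varepsilon<1/120 .$$
By (3) and Lemma 8, applied to $H_e-\eta_e$, we get $\mu_e=0$.

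*Part 3.* Completeness follows from Part 1. Suppose the pinned test fails with probability at most $\varepsilon=2^{-16}$. By (T3), we may choose $a_0=1$, $a_1=n$ and $\sigma_0=\sigma_1=0$ in Part 2. The resulting integers solve $E$. ∎

### A.5 Proof of Theorem 10 and Corollary 11

*The basic game.* Take $E$ from Theorem 1. The referee samples $\xi\in\mathbb T^4$ and a uniform index $s\in\{1,\dots,10\}$, using a fifth real for the latter.

- Alice receives $\xi$ and returns ten answers $\tau_1,\dots,\tau_{10}$.
- Bob receives $d_s$ and $L_s\xi$, but not $s$, and returns one answer.

They win if $\tau$ passes the test pinned at $n$ at the point $\xi$, and Bob's answer equals $\tau_s$. Call this game $G$.

If $n\in S$, both players answer according to the certificate from Theorem 9 and always win. Suppose $n\notin S$. We may assume that Bob's answers have the correct type, so his strategy is a certificate. It fails the test with probability more than $2^{-16}$. At each failing $\xi$, Alice either fails the test or disagrees with Bob for some $s$. Hence $\operatorname{val}(G)\le1-\gamma$, with $\gamma=2^{-20}$.

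*Repetition.* For a power of two $Q$, define a finite game $G^{(Q)}$ as follows. Alice learns the grid cube of side $1/Q$ containing $\xi$, together with $c(x,y)$ and $c_n(x,y)$. Bob learns $d_s$ and the grid cube containing $L_s\xi$. A question pair is *ambiguous* if it can arise from two different indices. The referee accepts ambiguous pairs outright, and otherwise applies the original rule.

Ambiguity forces $L_s\xi-L_{s'}\xi$ to lie within $3/Q$ of zero, for some $s'\ne s$ with $d_{s'}=d_s$. The maps $L_s$ are distinct, so this has probability $O(1/Q)$. For $n\notin S$ and all large $Q$, it follows that $\operatorname{val}(G^{(Q)})\le1-\gamma/2$.

Any strategies for the $r$-fold repetition of $G$ can be approximated in probability by strategies depending only on these finite questions, with $Q$ large. Such strategies win the repetition of $G^{(Q)}$ at least as often as that of $G$. By Theorem 2, the $r$-fold repetition of $G$ has value at most $e^{-\lambda r}$, with $\lambda$ independent of $n$ and $Q$.

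Fix $r$ with $e^{-\lambda r}\le\varepsilon$, and let $G_n$ be this repetition. Repetition preserves perfect strategies. The level sets of $c$ and $c_n$ are finite unions of rational polytopes, computable from $n$. This proves Theorem 10.

For the corollary, take $S$ to be the halting set. Membership in RE holds because $\operatorname{val}(G)>\varepsilon$ if and only if $\operatorname{val}_N(G)>\varepsilon$ for some $N$. ∎

### A.6 Proof of Theorem 12

Let $S\subseteq\{1,2,\dots\}$ be r.e. and undecidable. Take $E$ from Theorem 1 for the set $\{8^j:j\in S\}$. Extend certificates by a Borel map $F\colon\mathbb T\to\{0,\dots,99\}$.

For a parameter $t\in[0,1)$, sample $\xi$ and a further uniform $v\in[0,1)$. Check (T1), (T2), $K_0(x,y)=c(x,y)$, and
$$|\delta F(x,y)-100K_1(x,y)|\le1,\qquad\Big\|\frac{F(z+tv)-F(z)}{100}-v\Big\|\le\frac1{20}.\tag{4}$$
This test reads fifteen points. Let $I_j=[8^{-j},\,1.01\cdot8^{-j}]$, and suppose $t\in I_j$.

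*If $j\in S$,* take a solution with $a_0=1$ and $a_1=8^j$, and put $F=\lfloor100\varphi_{a_1}\rfloor$. Then $\delta F-100K_1\in\{-1,0\}$, and the second expression in (4) is at most $0.02$. The test always passes.

*Conversely,* suppose it fails with probability at most $\varepsilon=2^{-16}$. Take $a_0=1$, and obtain the other $a_i$ from Lemma 7. By Theorem 9, $a_1=8^{j'}$ for some $j'\in S$.

We have $\int\delta F(x,y)\,dy=F(x)$, and $|\delta F-100K_1|\le200$ everywhere. Integrating the first condition of (4) over $y$ therefore gives $\mathbb E|F/100-\bar K_1|\le0.01+2\varepsilon$. Together with Lemma 7,
$$\mathbb E\|F(x)/100-a_1x\|\le0.01+2\varepsilon+\sqrt{2\varepsilon}\le0.02 .$$
Both $z$ and $z+tv$ are uniform on $\mathbb T$. So the second condition of (4) gives
$$\mathbb E\|(a_1t-1)v\|\le0.04+0.05+\varepsilon<1/8 .$$
For real $u\ge\frac12$, however, $\int_0^1\|uv\|\,dv\ge\lfloor2u\rfloor/(8u)\ge1/8$. Hence $|a_1t-1|<\frac12$. This forces $j'=j$, so $j\in S$.

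*The game.* Sample $t$ uniformly and reveal it to both players. Then play the basic game of A.5 for the extended test, with Alice also receiving $v$. This is one semi-algebraic game $G^*$.

Let $w_j$ be the value when wins count only for $t\in I_j$, and $w_j'$ the value when they count only for $t\notin I_j$. Both players know $t$, so $\operatorname{val}(G^*)=w_j+w_j'$. By Lemma 5, both summands can be approximated from below, uniformly in $j$. If $\operatorname{val}(G^*)$ were computable, then $w_j$ would be computable uniformly in $j$.

But $w_j=|I_j|$ for $j\in S$, and $w_j\le(1-2^{-16}/15)\,|I_j|$ otherwise. This would decide $S$. ∎

### A.7 Proof of Theorem 13

Take $E$ from Theorem 1. Regard each $L_s$ as a map on $\mathbb T^5$ that ignores the last coordinate. By inspection, $L_s=\operatorname{pr}_{d_s}\circ g_s$ for some $g_s\in\mathrm{GL}_5(\mathbb Z)$, where $\operatorname{pr}_d$ keeps the first $d$ coordinates. Let $\mathcal M_d$ consist of the identity and the elementary matrices $I+E_{ij}$ with $i\ne j$ and $i,j>d$.

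Let $\mathcal A$ be the set of answer tuples $(\tau_1,\dots,\tau_{10})$. Join distinct vertices $(\xi,\tau)$ and $(\xi',\tau')$ in either of the following cases:

- $\xi'=\xi$;
- $\xi'=g_{s'}^{-1}Mg_s\xi$ and $\tau_s\ne\tau'_{s'}$, for some $s,s'$ with $d_s=d_{s'}$ and some $M\in\mathcal M_{d_s}$.

Let $V_n$ be the set of $(\xi,\tau)$ such that $\tau$ passes the test pinned at $n$ at the point $\xi$.

*Completeness.* In the second case, $L_{s'}\xi'=L_s\xi$. So the answers of a certificate that always passes form an independent subset of $V_n$ of measure 1.

*Soundness.* Let an independent Borel subset of $V_n$ have measure at least $1-\gamma$. It is the graph of a map $\tau(\xi)$ defined on a set of measure at least $1-\gamma$. Extend this map by a constant.

For $d\in\{2,3\}$, fix an index $s$ with $d_s=d$, and put $u_d(\zeta)=\tau_s(g_s^{-1}\zeta)$. All the matrices preserve measure, and $L_s\xi=L_{s'}\xi$ is a null event for $s\ne s'$. Independence therefore gives
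$$\Pr[u_d(M\zeta)\ne u_d(\zeta)]\le2\gamma,\qquad\Pr[\tau_{s'}(\xi)\ne u_d(g_{s'}\xi)]\le2\gamma,$$
for all $M\in\mathcal M_d$ and all $s'$ with $d_{s'}=d$.

Represent the possible answers by orthonormal vectors. By Theorem 3, the expected variance of $u_d$ over any two of the last $5-d\ge2$ coordinates is at most $8C\gamma$. The same bound then holds for each single one of them. By the Efron–Stein inequality, the expected variance given $\operatorname{pr}_d\zeta$ is at most $24C\gamma$.

If the answers have conditional probabilities $p_i$, this variance is $1-\sum p_i^2\ge1-\max p_i$. So the most likely answer $F_d(\operatorname{pr}_d\zeta)$ differs from $u_d(\zeta)$ with probability at most $24C\gamma$.

The certificate $(F_2,F_3)$ thus fails the pinned test with probability at most $\gamma+10(2+24C)\gamma$. Choose $\gamma=2^{-16}/(21+240C)$. Theorem 9 then gives $n\in S$. ∎

### A.8 Proof of Theorem 14

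Rewrite $P=0$ as a gate system $E$ with $a_0=1$. The gates are homogeneous. So $P$ has a rational zero if and only if $E$ has an integer solution with $a_0\ne0$.

Let $\Sigma_2$ and $\Sigma_3$ be the alphabets of $K$ and $H$, and define
$$p=\mathbf 1[\text{the free test passes}]+\mathbf 1[K_0(x,y)\ne K_0(z,w)].$$
The second term compares two independent, identically distributed bits, so its mean is at most $\frac12$.

If a solution with $a_0\ne0$ exists, the certificate from Theorem 9 always passes. Also $c_{a_0}$ is an unbiased bit. Hence $M(p)=\frac32$.

Suppose no such solution exists. A certificate that fails with probability more than $\varepsilon=2^{-16}$ earns at most $\frac32-\varepsilon$. For any other certificate, the integers from Lemma 7 solve $E$, so $a_0=0$. The corresponding $\sigma$ takes values in $\{0,1\}$, and
$$\Pr[K_0(x,y)\ne\sigma(x)]=\mathbb E|\bar K_0-\sigma|\le\sqrt{2\varepsilon},\qquad\Pr[K_0\ne\delta\sigma]\le82\varepsilon .$$
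Outside these two events, $\sigma(y)=\sigma(x+y)$. Since $y$ and $x+y$ are independent and uniform,
$$\Pr[K_0(x,y)\ne K_0(z,w)]\le2\sqrt{2\varepsilon}+\Pr[\sigma(x)\ne\sigma(z)]\le3\sqrt{2\varepsilon}+82\varepsilon<\tfrac14 .$$
Such a certificate earns at most $\frac54$. Hence $M(p)\le\frac32-2^{-16}$. ∎
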